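\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{url}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thrm]{Definition}
\newtheorem{remark}[thrm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathcal Z}
\newcommand{\Q}{\mathcal Q}
\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Y}{\mathcal Y}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N_0}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\XK}{\mathrm{XK}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Inductive limit structure in real rank zero]{On the inductive limit structure of C*-algebras of real rank zero}
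\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we show that a separable nuclear $\Z$-stable C*-algebra of real rank zero and stable rank one is approximately subhomogeneous exactly when its ideals satisfy the UCT. No assumption is made on the ideal lattice, on quasidiagonality, or on torsion in K-theory. In particular, the approximately subhomogeneous algebras of this kind are closed under inductive limits and under extensions with trivial boundary maps.
\end{abstract}

\maketitle

\section{Introduction}

The classification of finite C*-algebras of real rank zero has advanced by enlarging a stock of building blocks. After the finite dimensional algebras came circle algebras (\cite{Ell1}), homogeneous algebras and dimension drop intervals (\cite{EG}, \cite{DG}), generalized dimension drop intervals (\cite{AELL}), and certain Elliott--Thomsen algebras (\cite{ALZ}). Each of these theorems starts from a given inductive limit decomposition. Behind them lies the expectation (see \cite{Ell2}) that a well-behaved finite amenable C*-algebra has such a decomposition automatically, once all subhomogeneous algebras are admitted as blocks.

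For simple unital algebras which absorb the Jiang--Su algebra $\Z$ and satisfy the Universal Coefficient Theorem (UCT), this expectation has been confirmed by classification (see \cite{GLN}, \cite{TWW}, \cite{CGSTW}). For non-simple algebras of real rank zero and stable rank one, the familiar classes of blocks have turned out to be too small. Elliott's class is not closed under extensions with trivial boundary maps (\cite{DL}). Approximate homogeneity is not a local property (\cite{DE1}). Ordered total K-theory is not a complete invariant (\cite{AL}), and there are real rank zero limits of one-dimensional blocks outside the Dadarlat--Gong class (\cite{AEGL}). Approximate subhomogeneity of real rank zero extensions is also the subject of the recent preprint \cite{LZ}.

We consider approximately subhomogeneous (ASH) algebras, that is, limits of sequences
$$S_1\longrightarrow S_2\longrightarrow\cdots\longrightarrow A$$
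of arbitrary subhomogeneous C*-algebras. Our main result says that this class is large enough. Here $\Q$ is the universal UHF algebra.

\begin{thrm}\label{main}
Let $A$ be a separable nuclear C*-algebra of real rank zero and stable rank one, all of whose ideals satisfy the UCT. Then $A\otimes\Z$ is an ASH algebra, and $A\otimes\Q$ is an AT algebra.
\end{thrm}

This gives an intrinsic characterization, together with a local reduction of dimension.

\begin{thrm}\label{char}
For a separable $\Z$-stable C*-algebra $A$ of real rank zero and stable rank one, the following statements are equivalent.
\begin{enumerate}
\item $A$ is nuclear and all of its ideals satisfy the UCT.
\item $A$ is an ASH algebra.
\item $A$ is locally approximated by subhomogeneous subalgebras.
\item $A$ is locally approximated by subhomogeneous subalgebras of topological dimension at most four.
\end{enumerate}
\end{thrm}

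\begin{cor}\label{perm}
The class of separable $\Z$-stable ASH algebras of real rank zero and stable rank one is closed under sequential inductive limits, and under extensions in which both boundary maps are zero.
\end{cor}

We do not obtain a uniform bound on the dimensions in the inductive sequence of statement (2).

The proof does not classify the algebras in question. We first show that $A\otimes\Q$ is tracially AF, uniformly in its ideals. This step follows the strategy of \cite{TWW} and \cite{Sch}: a cone over $A$ is cut along an infinitesimal strip, where the UCT removes the obstruction. The cone comes from the classification of Razak--Jacelon stabilizations in the preprint \cite{OA}, which is used only in Lemma \ref{W}. The absorption argument of \cite{DG} (see also \cite[Section 5]{AELL}) then shows that $A\otimes\Q$ is AT.

The obstacle in passing from $\Q$ to $\Z$ is torsion. In Winter's method \cite{Win}, one joins two UHF algebras of coprime orders, and so no prime is inverted at both ends of the interval. We replace one end by the endomorphism algebra of a vector bundle over $\T^2$ of rank $k$ and Chern number one. Its unit is primitive in $\mathrm K_0$, and as a result its join with \emph{any} matrix algebra embeds in $\Z$. On the other hand, that unit is the sum of the class $k$, which can be made highly divisible, and the Bott class, which can be accommodated by explicit two-dimensional subalgebras. This gives local approximations, and they are then nested by means of a shape system.

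The paper is arranged as follows. Section 2 fixes notation and recalls ideal-related KK-theory. Section 3 contains stable uniqueness results. Section 4 proves the decomposition theorem and treats $A\otimes\Q$. Section 5 constructs the building blocks and a suitable model of $\Z$. In Section 6 we assemble these and prove the results stated above.

\section{Notation and preliminaries}

Homomorphisms are $*$-homomorphisms, and ideals are closed and two-sided. We write $\K$ for the compact operators, $\W$ for the Razak--Jacelon algebra (\cite{Jac}), $A^+$ for the algebra $A$ with a new unit adjoined, and $SA$ for $C_0(0,1)\otimes A$. The notation $F\subset_\eps C$ means that each element of $F$ has distance less than $\eps$ from $C$. Hilbert modules are countably generated.

\begin{definition}
A C*-algebra is \emph{subhomogeneous} if its irreducible representations have bounded finite dimension. Its \emph{topological dimension} is the largest covering dimension of the spaces of irreducible representations of a fixed dimension. A \emph{circle algebra} is a finite direct sum of matrix algebras over $C(\T)$ or $\C$. A \emph{one-dimensional complex} is an algebra
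$$\{(f,a)\in C([0,1],P_0)\oplus P_1: f(0)=\alpha_0(a),\ f(1)=\alpha_1(a)\},$$
where $\alpha_0,\alpha_1:P_1\to P_0$ are homomorphisms, not necessarily unital, between finite dimensional algebras. Circle algebras and one-dimensional complexes are semiprojective (\cite{ELP}).
\end{definition}

\begin{definition}
Let $\N$ denote the class of C*-algebras satisfying the hypotheses of Theorem \ref{main}. It is closed under passing to corners and under tensoring with $\mathrm M_m$ or $\Q$.
\end{definition}

In a separable algebra of real rank zero and stable rank one, the boundary maps associated with any ideal vanish (see \cite{LR}). Hence the inclusion of any hereditary subalgebra is injective on $\mathrm K_*$.

\begin{remark}[Conventions on approximation]\label{conv}
A \emph{test set} in a unital algebra is a finite self-adjoint set $F$ of contractions containing $1$, and $F^2\supset F$ is the set of products of two of its elements. Each approximation argument below has a parameter $\eps$. We write $x\approx y$ if $\|x-y\|$ is bounded by a function of $\eps$ alone which tends to zero with $\eps$. In particular, the bound is independent of all matrix sizes. The notation $F\subset_\approx C$ has the corresponding meaning.

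For maps $\phi,\psi$ from $F$ to a stable algebra $R$, we write $\phi\sim\psi$ if there is a unitary $u\in R^+$ with $u\phi(a)u^*\approx\psi(a)$ for $a\in F$. Since $R$ is stable, it is enough to implement the equivalence by a partial isometry, and zero summands may be ignored.

If $\phi(F)\subset qRq$, where $q=\phi(1)$ is a projection, and $\phi(F)\subset_\approx C$, then after conjugating $C$ by a unitary $u\approx1$ we have $q\in C$ and $\phi(F)\subset_\approx qCq$. We call this \emph{cutting down}.
\end{remark}

\begin{definition}[\cite{MN}, \cite{G2}]
Let $X$ be the set of subsets of $\{1,\dots,k\}$, with the upward closed families as open sets. A C*-algebra over $X$ is the same thing as a C*-algebra $A$ with $k$ specified ideals $A(1),\dots,A(k)$. For $T\in X$ put $A(T)=\bigcap_{j\in T}A(j)$, with $A(\emptyset)=A$. The groups $\mathrm K_*(A(T))$, with the maps induced by inclusions, form a graded module $\XK(A)$ over the incidence ring of $X$.

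A homomorphism $A\to R$ is \emph{equivariant} if it maps each $A(j)$ into $R(j)$. A representation $\alpha$ on a Hilbert $R$-module $\E$ is equivariant if $\alpha(A(j))\E\subset\E R(j)$ for each $j$. A \emph{Cuntz pair} is a pair $(\alpha,\beta)$ of equivariant representations on $\E$ with $\alpha(a)-\beta(a)\in\K(\E)$ for all $a$.
\end{definition}

For separable $A$ and $R$, the group $\KK(X;A,R)$ consists of the homotopy classes of Cuntz pairs on $\ell^2(R)$, and the zero class is that of the pairs $(\gamma,\gamma)$. A pair on another module is stabilized by adding the zero pair on $\ell^2(R)$. See \cite[Section 12]{G2}; all our domains are nuclear.

\begin{thrm}[Bentmann \cite{Ben}]\label{UCT}
Let $A\in\N$ be given any $k$ ideals, and let $R$ be a separable C*-algebra over $X$. There is a natural exact sequence
$$0\to\mathrm{Ext}^1(\XK(A)[1],\XK(R))\to\KK(X;A,R)\to\mathrm{Hom}(\XK(A),\XK(R))\to0,$$
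and the same holds with $SA$ in place of $A$. An element of $\KK(X;A,A)$ which is invertible on $\XK(A)$ is invertible. Moreover, $\mathrm{Ext}^1(\XK(A),M)=0$ for any module $M$ consisting of divisible groups.
\end{thrm}

Indeed, $A$ has vanishing boundary maps, and it lies in the bootstrap class over $X$ by \cite[Corollary 4.13]{MN}, so \cite[Section 5]{Ben} applies. For the last statement, it is shown in \cite[Section 4]{Ben} that $\XK(A)$ has a finite filtration with subquotients $P^T\otimes G$, where $G$ is an abelian group and $P^T$ is the projective module representing evaluation at $T$. One has $\mathrm{Ext}^1(P^T\otimes G,M)=\mathrm{Ext}^1_{\mathbb Z}(G,M(T))=0$.

We also use the following shape system (cf.\ \cite{Bl}). Let $A$ be separable and unital, and let $(a_i)$ be dense in its unit ball. Let $\F$ be the universal unital C*-algebra generated by a sequence of contractions $x_i$, and define $\pi:\F\to A$ by $\pi(x_i)=a_i$. Choose $(f_j)$ dense in $\ker\pi$. Let $\F_n$ be the quotient of $\F$ by the relations $\|f_j\|\le1/n$, $j\le n$. Then $A=\varinjlim\F_n$, with surjective connecting maps.

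\begin{remark}\label{soft}
A unital homomorphism $\rho$ from $\F$ is an arbitrary choice of contractions $\rho(x_i)$. Polynomials in the $x_i$ are dense in $\F$. Hence $\rho$ and $\rho'$ are as close as we wish on a given finite set, provided that $\|\rho(x_i)-\rho'(x_i)\|<\delta$ for $i\le i_0$, where $\delta$ and $i_0$ depend only on the set and the tolerance. In particular, for $\delta$ and $i_0$ depending only on $n$, if $\rho$ factors through $\F_{2n}$ then $\rho'$ factors through $\F_n$.
\end{remark}

\begin{definition}
Let $Z$ be nuclear. A homomorphism $C\to A\otimes Z$ is \emph{liftable} if it lifts to a homomorphism $C\to\F_n\otimes Z$ for some $n$. A subalgebra of $A\otimes Z$ is liftable if its inclusion is.
\end{definition}

\begin{lem}\label{lift}
$(1)$ Every homomorphism with semiprojective domain is liftable.

$(2)$ Liftability is preserved by restriction, by tensoring with the identity map of a nuclear algebra, by composing with $\id_A\otimes\rho$ for a homomorphism $\rho:Z\to Z'$, by block diagonal sums, and by conjugating with a unitary of $(A\otimes Z)^+$.

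$(3)$ If $C\subset A\otimes Z$ is liftable and contains $1\otimes q$, where $q\in Z$ is a projection, then $(1\otimes q)C(1\otimes q)$ is a liftable subalgebra of $A\otimes qZq$.
\end{lem}
\begin{proof}
We have $A\otimes Z=\varinjlim\F_n\otimes Z$, with surjective connecting maps. This gives (1). It also shows that unitaries lift to finite stages, and the rest of (2) is clear. For (3), let $\nu$ be a lift. For large $n$ we have $\|\nu(1\otimes q)-1\otimes q\|<1$ in $\F_n\otimes Z$. The standard unitary carrying the first projection to the second maps to $1$ in $(A\otimes Z)^+$. Conjugate $\nu$ by it.
\end{proof}

\section{Stable uniqueness results}

The first lemma is an approximate, ideal-related form of the stable uniqueness theorem of Lin and of Dadarlat and Eilers (see \cite{DE2}, \cite{G2}). We include a direct proof.

\begin{lem}\label{stable}
Let $(\alpha,\beta)$ be a Cuntz pair on $\E$ whose class in $\KK(X;A,R)$ is zero. Let $F\subset A$ be a finite set of contractions, and let $\eps>0$. There are an equivariant representation $\gamma$ on a module $\E'$ and a unitary $u\in1+\K(\E\oplus\E')$ such that
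$$u(\alpha(a)\oplus\gamma(a))u^*\approx\beta(a)\oplus\gamma(a),\qquad a\in F.$$
\end{lem}
\begin{proof}
After stabilizing, choose a homotopy $(\alpha_t,\beta_t)$ on $\ell^2(R)$ with $(\alpha_0,\beta_0)=(\alpha,\beta)$ and $\alpha_1=\beta_1$. The paths $\beta_t(a)$ are strictly continuous, and the paths $d_t(a)=\alpha_t(a)-\beta_t(a)$ are norm continuous. The algebra $C([0,1],R\otimes\K)$ has a quasicentral approximate unit consisting of constant functions $e$. Put
$$w=\begin{pmatrix}\cos\frac\pi2e&-\sin\frac\pi2e\\ \sin\frac\pi2e&\cos\frac\pi2e\end{pmatrix}.$$
For a suitable $e$, and for all $t$ and all $a\in F$, the unitary $w$ approximately commutes with $\beta_t(a)\oplus\beta_t(a)$, and $w(d_t(a)\oplus0)w^*\approx0\oplus d_t(a)$. Since $w-1$ is compact, it also approximately commutes with $\beta_s(a)\oplus\beta_t(a)$ when $|s-t|\le1/n$, for $n$ large enough. Increasing $n$, we get
$$w(\alpha_s(a)\oplus\beta_t(a))w^*\approx\beta_s(a)\oplus\alpha_t(a),\qquad|s-t|\le1/n.$$
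Put $t_i=i/n$ and
$$\gamma=\beta_{t_1}\oplus\alpha_{t_1}\oplus\cdots\oplus\beta_{t_{n-1}}\oplus\alpha_{t_{n-1}}\oplus\beta_{t_n}.$$
In $\alpha_0\oplus\gamma$, apply $w$ to the pairs of summands $(1,2),(3,4),\dots$, and then to the pairs $(2,3),(4,5),\dots$. As $\alpha_1=\beta_1$, the result is approximately $\beta_0\oplus\gamma$. Only two errors are added, whatever $n$ is.
\end{proof}

Only a compact part of $\gamma$ takes part in this equivalence. The next lemma allows us to exchange that part for a more convenient map.

\begin{lem}\label{transport}
Let $F$ be a test set in a unital algebra $E$. Let $\Pi$ be a unital representation of $E$ on a Hilbert $R$-module $\E$, and let $\Lambda:E\to\mathcal L(\E')$ be unital and completely positive. Let $d_0(a),d_1(a)\in\K(\E)$ have norm at most $2$, and let $u\in1+\K(\E)$ be a unitary with
$$u(\Pi(a)+d_0(a))u^*\approx\Pi(a)+d_1(a),\qquad a\in F.$$
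Let $e\in\mathcal L(\E)$ be a positive contraction which approximately commutes with $\Pi(F)$ and acts approximately as a unit on $u-1$ and on all $d_i(a)$. Suppose that $x\in\mathcal L(\E,\E')$ satisfies $x^*\Lambda(a)x\approx e\Pi(a)e$ for $a\in F^2$. Then there is a unitary $u'\in1+\K(\E')$ with
$$u'(\Lambda(a)+xd_0(a)x^*)u'^*\approx\Lambda(a)+xd_1(a)x^*,\qquad a\in F.$$
\end{lem}
\begin{proof}
Taking $a=1$ gives $x^*x\approx e^2$. For $a\in F$, put $y=\Lambda(a)x-x\Pi(a)$. By the Schwarz inequality,
$$y^*y\le x^*\Lambda(a^*a)x-x^*\Lambda(a^*)x\Pi(a)-\Pi(a^*)x^*\Lambda(a)x+\Pi(a^*)x^*x\Pi(a)\approx0.$$
So $\Lambda(a)x\approx x\Pi(a)$ and, by taking adjoints, $x^*\Lambda(a)\approx\Pi(a)x^*$. With $v=u-1$, the hypotheses on $u$ read
$$v+v^*+v^*v=0=v+v^*+vv^*,$$
$$d_0(a)+v\Pi(a)+vd_0(a)\approx d_1(a)+\Pi(a)v+d_1(a)v.$$
Multiply by $x$ on the left and $x^*$ on the right. Since $x^*x$ acts approximately as a unit on $v$ and $d_i(a)$, the same relations hold approximately for $xvx^*$, $xd_i(a)x^*$ and $\Lambda(a)$. Let $u'$ be the unitary in the polar decomposition of $1+xvx^*$.
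\end{proof}

We recall \cite[Theorem 3.3]{G1}, for a nuclear domain $A$. Let $\gamma:A\to M$ be a homomorphism and $\beta:A\to M$ a completely positive map. If $\beta(a)$ lies in the ideal generated by $\gamma(a)$ for each $a\ge0$, then $\beta$ is a pointwise limit of finite sums of maps $a\mapsto y^*\gamma(a)y$. In real rank zero, finitely many ideals suffice for a given accuracy.

\begin{lem}\label{dom}
Let $A$ be separable, nuclear and of real rank zero, let $F\subset A$ be finite, and let $\delta>0$. There are projections $p_1,\dots,p_k\in A$ with the following property. Let $\gamma:A\to M$ be a homomorphism and $\beta:A\to M$ a completely positive contraction, such that $\beta(p_j)$ lies in the ideal generated by $\gamma(p_j)$ for each $j$. Then there are finitely many $y_i\in M$ with
$$\Big\|\beta(a)-\sum_iy_i^*\gamma(a)y_i\Big\|<\delta,\qquad a\in F.$$
\end{lem}
\begin{proof}
Let $(p_j)$ be dense in the set of projections of $A$. Suppose that, for each $k$, there is a counterexample $(M_k,\gamma_k,\beta_k)$ for $p_1,\dots,p_k$. Choose $m_k$ so large that each $\beta_k(p_j)$, $j\le k$, is within $1/k$ of $y^*(\gamma_k(p_j)\otimes1_{m_k})y$ for some column $y$ of norm at most $2$. The maps $\gamma_k\otimes1_{m_k}$ and $\beta_k\otimes e_{11}$ define maps $\gamma$ and $\beta$ into
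$$\prod_k\mathrm M_{m_k}(M_k)\Big/\bigoplus_k\mathrm M_{m_k}(M_k).$$
Then $\beta(p)$ lies in the ideal generated by $\gamma(p)$ for every $p_j$, and so for every projection $p$. Each $a\ge0$ is a limit of linear combinations of projections in $\overline{aAa}$, so the same holds for $a$. Apply the theorem just recalled, and take the $(1,1)$ entry at a large index $k$. This is a contradiction.
\end{proof}

The following proposition turns a factorization in KK-theory into a stable approximation.

\begin{prop}\label{factor}
Let $A$, $C$ and $R$ be separable C*-algebras over $X$, with $A$ unital and nuclear and $R$ stable. Assume that $C$, $R$, and all $C(j)$ and $R(j)$ are generated as ideals by projections. Let $F\subset A$ be a test set. Suppose that the following are given.
\begin{enumerate}
\item A direct sum $D=D_1\oplus\cdots\oplus D_k$ of matrix algebras, and unital completely positive maps $\lambda:A\to D$ and $\varphi:D\to A$, with $\varphi(D_j)\subset A(j)$ and $\varphi\lambda(a)\approx a$ for $a\in F^2$.
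\item A homomorphism $\eta:D\to R$ such that $\eta(D_j)$ generates the ideal $R(j)$.
\item Equivariant homomorphisms $\phi_0,\phi_1:A\to R$ and $\iota:C\to R$ with $[\phi_0]-[\phi_1]\in\iota_*\KK(X;A,C)$.
\end{enumerate}
Then there are $N$, $n$, a map $\psi:F\to\mathrm M_n(C)$, and a map $\psi'$ from $F$ to a finite dimensional subalgebra of $R$, such that
$$\phi_0\oplus(\eta\lambda)^{\oplus N}\sim\phi_1\oplus\iota\psi\oplus\psi'\quad\text{on }F.$$
\end{prop}
\begin{proof}
Choose a Cuntz pair $(\alpha,\beta)$ on a Hilbert $C$-module $\E_1$ with $\iota_*[\alpha,\beta]=[\phi_0]-[\phi_1]$. The pair $(\phi_0\oplus(\beta\otimes1),\phi_1\oplus(\alpha\otimes1))$ on $R\oplus(\E_1\otimes_\iota R)$ has class zero. Lemma \ref{stable} gives an equivariant $\gamma$ on a module $\E_2$ and a unitary $u$. We are in the setting of Lemma \ref{transport}, with $E=A^+$, with $\Pi$ the unital extension of $0\oplus(\beta\otimes1)\oplus\gamma$, and with
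$$d_0=\phi_0\oplus0\oplus0,\qquad d_1=\phi_1\oplus((\alpha-\beta)\otimes1)\oplus0.$$
Take $e=1\oplus(e_1\otimes1)\oplus e_2$, where $e_i$ is far out in a quasicentral approximate unit of $\K(\E_i)$.

Write $A^+=A\oplus\C$, and extend $\lambda$ and $\varphi$ by the identity on an extra summand $D_0=\C$. Put $C(0)=C$. The completely positive map $\Psi=e_1\beta^+(\varphi(\cdot))e_1$ sends $D_j=\mathrm M_d$ into $\K(\E_1C(j))$. The ideal $C(j)$ is generated by projections. Hence the positive matrix $[\Psi(e_{st})]$ is arbitrarily close to a matrix $[y_s^*y_t]$ with $y_s\in\K(\E_1,qC^r)$, for some $r$ and some projection $q\in\mathrm M_r(C(j))$. Thus $\Psi|_{D_j}$ is close to the compression of $b\mapsto b\otimes q$ by the column $(y_s)$.

Summing over $j$, we obtain a homomorphism $\eta_1:D_0\oplus D\to\mathrm M_n(C)$ with $\eta_1(D_j)\subset\mathrm M_n(C(j))$, and an operator $x_1\in\K(\E_1,\eta_1(1)C^n)$, such that
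$$x_1^*\eta_1\lambda(a)x_1\approx e_1\beta^+(a)e_1,\qquad a\in F^2\cup\{1_{A^+}\}.$$
In the same way, obtain $\eta_2$ and $x_2$ for $\gamma$, over $R$. Lemma \ref{transport}, with $x=1\oplus(x_1\otimes1)\oplus x_2$, gives
$$\phi_0\oplus\iota\eta_1\lambda\oplus\eta_2\lambda\sim\phi_1\oplus\iota\psi\oplus\eta_2\lambda,\qquad\psi=\eta_1\lambda+x_1(\alpha-\beta)x_1^*.$$
Finally, $\iota\eta_1\oplus\eta_2$ sends a minimal projection of $D_j$ into the ideal generated by its image under $\eta$. So there are $N$ and a homomorphism $\eta_3:D\to R$ such that $\iota\eta_1\oplus\eta_2\oplus\eta_3$ is equivalent to $\eta^{\oplus N}$ on $D$. Add $\eta_3\lambda$ to both sides.
\end{proof}

\section{Decomposition results}

Throughout this section $A\in\N$ is unital and $B=A\otimes\Q$. Fix a trace preserving embedding $\W\subset\Q$, and write $\tau$ for both traces. We use the following two classification theorems.

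\begin{thrm}[\cite{OA}]\label{OAthm}
If two separable nuclear C*-algebras $B$ and $D$ have isomorphic topological cones of extended lower semicontinuous traces, then $B\otimes\W\otimes\K\cong D\otimes\W\otimes\K$.
\end{thrm}

\begin{thrm}[{\cite[Theorem 1.0.1]{Rob}}]\label{Robthm}
Let $E$ be stably isomorphic to a sequential inductive limit of one-dimensional complexes with trivial $\mathrm K_1$, and let $B$ have stable rank one. Every morphism $\mathrm{Cu}^\sim(E)\to\mathrm{Cu}^\sim(B)$ which sends the class of a strictly positive element below the class of a strictly positive element is induced by a homomorphism $E\to B$. This homomorphism is unique up to approximate unitary equivalence.
\end{thrm}

\begin{lem}\label{W}
Every finite subset of $A\otimes\W$ is contained, to within any tolerance, in a unital finite dimensional subalgebra of $B$.
\end{lem}
\begin{proof}
The algebra $B$ has real rank zero and stable rank one, and $\mathrm K_0(B)$ is unperforated. So $\mathrm K_0(B)$ is a dimension group, and there is a unital AF subalgebra $D\subset B$ whose inclusion is an order isomorphism on $\mathrm K_0$. For algebras of real rank zero and stable rank one, the Cuntz semigroup is the completion of the semigroup of projections (\cite{CEI}). Hence the inclusion is an isomorphism on $\mathrm{Cu}$, and so also on $\mathrm{Cu}^\sim$. For exact algebras, the cone of traces is the cone of functionals on $\mathrm{Cu}$ (\cite{ERS}).

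By Theorem \ref{OAthm}, the algebra $A\otimes\W\cong B\otimes\W$ is stably isomorphic to $D\otimes\W$. The latter is a limit of one-dimensional complexes with trivial $\mathrm K_1$. By Theorem \ref{Robthm}, the inclusion $A\otimes\W\to B$ is approximately unitarily equivalent to a homomorphism into $D$.
\end{proof}

\begin{thrm}\label{decom}
Let $F\subset A$ be a test set and let $\eps>0$. There are $m$, a finite dimensional subalgebra $D\subset A\otimes\mathrm M_m$ with unit $P$, and a projection $z\in\mathrm M_m$, such that
\begin{enumerate}
\item $\|[P,a\otimes1]\|<\eps$ and $P(a\otimes1)P\in_\eps D$ for $a\in F$;
\item $1-P\le1\otimes z$, and the normalized trace of $z$ is less than $\eps$.
\end{enumerate}
\end{thrm}
\begin{proof}
It is enough to obtain (1) with errors $\approx0$. We divide the proof into four parts.

(a) \emph{An infinitesimal strip.} Choose $c\in\W_+$ of norm one with $\tau(c)>1-\eps/2$. Its spectrum is $[0,1]$, and its spectral measure has full support and gives mass less than $\eps$ to $[0,1/2]$. Put $w=(c-1/2)_+$. Choose a projection $z\in\Q$ with $\tau(z)<\eps$ and $1-z\in\overline{w\Q w}$.

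Fix $t_0\in(1/5,3/10)$ which is not an atom of the spectral measure. Let $h_n$ be the function of $c$ which is $0$ on $[0,t_0]$, is $1$ on $[t_0+1/n,1]$, and is linear in between. Let $g_n$ be a function of $c$ with values in $[0,1]$ which is $1$ on $[t_0,t_0+1/n]$ and is supported within $1/n$ of this interval. These define $h$ and $g$ in the ultrapower $\W_\omega$, and $gh(1-h)=h(1-h)$.

The measure of the support of $g_n$ tends to zero. By strict comparison in $\W$, for fixed $N$ and large $n$ we can move $N$ orthogonal copies of $g_n$ under the part of $c$ in $(0,1/10)$, and $N$ more under the part in $(2/5,1/2)$. Thus, for each $N$, there are $v_1^0,\dots,v_N^0,v_1^1,\dots,v_N^1\in\W_\omega$ with
\begin{equation}\label{vs}
(v_l^i)^*v_{l'}^{i'}=\delta_{ii'}\delta_{ll'}\,g,\qquad hv_l^i=i\,v_l^i,\qquad gv_l^i=0=wv_l^i.
\end{equation}
Let $\W'\subset\W_\omega$ be a separable subalgebra containing $h$, $g$, and such elements for every $N$. By Lemma \ref{W}, there are unital finite dimensional subalgebras $D_n\subset B$ with $A\otimes\W'\subset\prod_\omega D_n$. This ultraproduct has real rank zero and stable rank one. Choose a separable subalgebra $\D'$ of it which has both properties and contains $A\otimes\W'$, and put
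$$\D=\D'\otimes\Q\subset\prod\nolimits_\omega(D_n\otimes\Q)\subset(B\otimes\Q)_\omega.$$
We regard $A$ and $\W_\omega$ as commuting subalgebras of $(B\otimes\Q)_\omega$.

Let $H$ be the hereditary subalgebra of $\D$ generated by $h(1-h)$. The element $g$ acts as a unit on $H$. Multiplication by $A$ defines a unital homomorphism $A\to M(H)$. We also have the homomorphism
$$\sigma:SA\to H,\qquad\sigma(f\otimes a)=f(h)a.$$

(b) \emph{The obstruction vanishes.} Let $p_1,\dots,p_k\in A$ be any projections. Put $A(j)=\overline{Ap_jA}$ and $H(j)=\overline{Hp_jH}$. Then $\sigma$ is equivariant. We claim that $[\sigma]=0$ in $\KK(X;SA,H)$.

For $T\in X$, the composite $\mathrm K_*(SA(T))\to\mathrm K_*(H(T))\to\mathrm K_*(\D)$ is zero, because $\sigma$ extends to a homomorphism $C_0(0,1]\otimes A\to\D$. The second map is injective, because $H(T)$ is hereditary in $\D$. Hence $\XK(\sigma)=0$. All the groups in $\XK(H)$ are divisible, so the claim follows from Theorem \ref{UCT}.

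(c) \emph{Making the spectrum discrete.} Let $\chi$ be the characteristic function of $[1/2,1]$. Let $\chi_0:[0,1]\to[0,1]$ be continuous, equal to $0$ on $[0,1/3]$ and to $1$ on $[2/3,1]$. Choose $f\in C_0(0,1)$ with $0\le f\le1$ and $f=1$ on $[1/3,2/3]$. Let $G$ be the test set in $(SA)^+\subset C([0,1],A)$ consisting of
$$1,\qquad\chi_0f\otimes1,\qquad(\chi_0-\chi_0^2)\otimes1,\qquad f\otimes a\quad(a\in F).$$
Let $\zeta_1,\dots,\zeta_{L-1}$ be the tent functions at the points $i/L$. Choose $L$ so large that
$$y\approx y(0)\Big(1-\sum_i\zeta_i\Big)+\sum_i\zeta_i\otimes y(i/L),\qquad y\in G^2.$$
Let $p_1,\dots,p_k$ be given by Lemma \ref{dom} for the set of all values $y(i/L)$, $y\in G^2$, and the tolerance $\eps/L$.

By (b) and Lemma \ref{stable}, there are an equivariant representation $\Gamma$ of $SA$ on a Hilbert $H$-module $\E$ and a unitary $u\in1+\K(H\oplus\E)$ which approximately carries $\sigma\oplus\Gamma$ to $0\oplus\Gamma$ on $G\setminus\{1\}$. Take $e$ far out in a quasicentral approximate unit of $\K(\E)$.

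The map $\beta_i(a)=e\Gamma(\zeta_i\otimes a)e$ sends $p_j$ into $\K(\E H(j))$. Apply Lemma \ref{dom} in $\mathcal L(\E\oplus H)$, with $\gamma$ the action of $A$ on $H$. It approximates $\beta_i$, to within $\eps/L$, by a compression of a finite multiple of that action. The positive compact operator $e(1-\sum_i\Gamma(\zeta_i\otimes1))e$ is close to $x_0^*x_0$ for an operator $x_0$ from $\E$ to a finite sum of copies of $H$. Together these give $s_1,\dots,s_N\in[0,1)$ and $x\in\mathcal L(\E,H^N)$ such that
$$x^*\operatorname{diag}(y(s_1),\dots,y(s_N))\,x\approx e\Gamma^+(y)e,\qquad y\in G^2.$$
Apply Lemma \ref{transport} with $1\oplus e$ and $1\oplus x$. Put
$$h'=\operatorname{diag}(h,s_1,\dots,s_N),\qquad s'=\operatorname{diag}(0,s_1,\dots,s_N).$$
We obtain a unitary $u'\in1+\mathrm M_{N+1}(H)$ such that
\begin{equation}\label{disc}
f_1(h')a\approx u'^*f_1(s')au'\qquad\text{for }f_1\otimes a\in G\setminus\{1\},
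\end{equation}
where $A$ acts diagonally.

(d) \emph{Cutting.} Let $b=(\chi-\chi_0)(s')$. This is a scalar diagonal matrix with $b=f(s')b$. Put $\tilde b=u'^*bu'$ and $Q=\chi_0(h')+\tilde b$. By \eqref{disc} we have $\tilde b\approx f(h')\tilde b$. Using \eqref{disc} again,
$$\chi_0(h')\tilde b\approx u'^*\chi_0(s')bu',\qquad a\tilde b\approx u'^*abu'\quad(a\in F).$$
Since $\chi_0(s')+b$ is a projection, the first relation, its adjoint, and \eqref{disc} for $\chi_0-\chi_0^2$ give $Q^2\approx Q$. Since $b$ commutes with $A$, the second relation and its adjoint give $[Q,a]\approx0$ for $a\in F$. Moreover $Q=Q_0+d$, where
$$Q_0=\operatorname{diag}(\chi_0(h),\chi(s_1),\dots,\chi(s_N)),\qquad d=\tilde b-b\in\mathrm M_{N+1}(H).$$

Consider the row $V=(g^{1/2},v_1^{\chi(s_1)},\dots,v_N^{\chi(s_N)})$, whose entries commute with $A$. By \eqref{vs}, we have $V^*V=g\otimes1_{N+1}$ and $\chi_0(h)V=VQ_0$. Hence the self-adjoint element $P_0=\chi_0(h)+VdV^*$ of $\D$ satisfies
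$$P_0^2-P_0=V(Q^2-Q)V^*\approx0,\qquad[P_0,a]=V[Q,a]V^*\approx0\quad(a\in F).$$
Also $AP_0\subset\D$ and $P_0w=w$. So $P=\chi(P_0)$ is a projection in $\D$ which approximately commutes with $F$ and satisfies $PAP\subset\D$ and $P\ge1-z$.

Represent $P$ by projections $P_n\in D_n\otimes\Q$. For a suitable $n$, the projection $P_n$ approximately commutes with $F$, and $P_nFP_n$ is approximately contained in a unital finite dimensional subalgebra $D$ of the AF algebra $P_n(D_n\otimes\Q)P_n$. Also $P_n(1-z)\approx1-z$. Conjugating by unitaries close to $1$, we may move $z$ into a unital matrix subalgebra $\mathrm M_m$ of $\Q\otimes\Q$, move $D$ into $A\otimes\mathrm M_m$, and arrange that the unit of $D$ majorizes $1\otimes(1-z)$.
\end{proof}

\begin{remark}\label{data}
Apply Theorem \ref{decom} to $F^2$, and let $D_1,\dots,D_k$ be the simple summands of $D$. Make $A$ an algebra over $X$ by letting $A(j)\otimes\mathrm M_m$ be the ideal generated by $D_j$. Let $\lambda(a)$ be the image of $P(a\otimes1)P$ under a conditional expectation onto $D$, and put $\theta(a)=(1-P)(a\otimes1)(1-P)$. Then
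$$a\otimes1_m\approx\theta(a)+\lambda(a),\qquad a\in F.$$
Let $\varrho$ be a state of $\mathrm M_m$ with $\varrho(z)=0$, and put $\varphi=(\id\otimes\varrho)|_D$. Since $(\id\otimes\varrho)(P(a\otimes1)P)=a$, the maps $\lambda$ and $\varphi$ satisfy hypothesis (1) of Proposition \ref{factor}.
\end{remark}

\begin{thrm}\label{AT}
Let $F\subset A$ be a test set and let $\eps>0$. There are $m$ and a unital circle subalgebra $E\subset A\otimes\mathrm M_m$ with $F\otimes1\subset_\eps E$.
\end{thrm}
\begin{proof}
Take $D$, $P$, $\lambda$ and $X$ as in Remark \ref{data}, and regard $D$ as a subalgebra of $B$. For each $T\in X$, choose countably many projections in $A(T)\otimes\K$, each with a unitary in its corner, whose classes generate $\mathrm K_*(A(T))$. Each choice defines a homomorphism $C(\T)\otimes\Q\to B(T)\otimes\K$. Let $\iota:C\to B\otimes\K$ be the direct sum of these maps, where a summand chosen for $T$ belongs to $C(j)$ exactly when $j\in T$.

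Then $\XK(\iota)$ is surjective, and its domain, range and kernel consist of rational vector spaces. By Theorem \ref{UCT}, the class of the inclusion $A\to B$ lies in $\iota_*\KK(X;A,C)$. Apply Proposition \ref{factor} with $\phi_1=0$. It gives $N$, $n$, a circle algebra $E_0$, and a homomorphism $\mu:E_0\to\mathrm M_n(B)$ such that
\begin{equation}\label{stAT}
\{a\oplus\lambda(a)^{\oplus N}\oplus0:a\in F\}\subset_\approx\mu(E_0).
\end{equation}

Now apply Theorem \ref{decom} to $B\in\N$, with a large test set and a small tolerance $\delta<1/(N+1)$. We obtain $D'\subset B\otimes\mathrm M_{m'}$, $P'$ and $z'$. Write $b$ for $b\otimes1$, and put $\theta'(b)=(1-P')b(1-P')$. By semiprojectivity, we may arrange the following.
\begin{itemize}
\item The map $\theta'\mu$ is close to a homomorphism on the finitely many elements of $E_0$ used in \eqref{stAT}.
\item On $D$, the map $\theta'$ is close to a homomorphism $\theta_D$, and $b\mapsto P'bP'$ is close to a homomorphism $\lambda_D:D\to D'$.
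\item For $a\in F$, the element $P'(1-P)a(1-P)P'$ is close to an element $a'$ of the corner of $D'$ orthogonal to $\lambda_D(P)$.
\end{itemize}
Let $e$ be a minimal projection of $D$. Since $1-P'\le1\otimes z'$, we have
$$N[\theta_D(e)]\le N[e\otimes z']\le[e\otimes(1-z')]\le[\lambda_D(e)].$$
So $\lambda_D$ is equivalent to $\theta_D^{\oplus N}\oplus\rho$ for some homomorphism $\rho$ on $D$. Therefore, for $a\in F$,
$$a\approx\theta'(a)+\lambda_D\lambda(a)+a'\sim\big(\theta'(a)\oplus\theta'\lambda(a)^{\oplus N}\big)\oplus\rho\lambda(a)\oplus a'.$$
By \eqref{stAT}, the first term lies approximately in a homomorphic image of $E_0$. The other two lie in finite dimensional algebras. Cutting down, we find that $F$ lies approximately in a homomorphic image of a circle algebra in $A\otimes\Q\otimes\mathrm M_{m'}$. By semiprojectivity, we may take this image to be in some $A\otimes\mathrm M_m$.

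Each summand of the image is a matrix algebra over the algebra generated by a unitary. If that unitary does not have full spectrum, use real rank zero to replace it by a nearby unitary with finite spectrum. This gives a circle subalgebra $E$. It is unital because it approximately contains $1$.
\end{proof}

\section{Existence results}

We first realize $\mathrm K_0$, with its torsion and its ideal structure, by one-dimensional complexes inside a suspension.

\begin{lem}\label{model}
Let $R$ be a separable C*-algebra over $X$ such that each $R(T)$ has an approximate unit of projections. There are a separable C*-algebra $B_R$ over $X$ and an injective equivariant homomorphism $\iota_R:B_R\to C(\T)\otimes R\otimes\K$ with the following properties.
\begin{enumerate}
\item $B_R$ is the closure of an increasing union of one-dimensional complexes.
\item $B_R$ and each $B_R(j)$ are generated as ideals by projections.
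\item Followed by the projection onto the summand $SR$, the map $\iota_R$ induces an isomorphism $\XK_1(B_R)\to\XK_1(SR)$.
\end{enumerate}
\end{lem}
\begin{proof}
For each $T\in X$, choose one projection in $R(T)\otimes\K$ from each non-zero equivalence class. This gives a countable set of \emph{generators} $e$, each with a label $T_e$ and a projection $q_e$. A \emph{relation} is a triple $r=(T_r,m_r^0,m_r^1)$, where $m_r^0$ and $m_r^1$ are non-zero finite sums of generators $e$ with $T_e\supset T_r$, such that the two corresponding direct sums of projections are equivalent.

Put $P_0=\bigoplus_e\K$ and $P_1=\bigoplus_r\C$. Choose homomorphisms $\alpha_i:P_1\to P_0$ such that $\alpha_i(1_r)$ has rank vector $m_r^i$, and define
$$B_R=\{(f,a)\in C([0,1],P_0)\oplus P_1:f(0)=\alpha_0(a),\ f(1)=\alpha_1(a)\}.$$
Let $B_R(j)$ consist of the elements supported on the summands whose labels contain $j$. Statement (1) is clear.

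Let $\bar r=(T_r,m_r^1,m_r^0)$. The images of $1_r\vee1_{\bar r}$ under $\alpha_0$ and $\alpha_1$ have the same rank vector. So this projection extends to a projection of $B_R(T_r)$. Every generator $e$ occurs in the relation $(T_e,e,e)$. Hence these projections prove (2).

Let $\iota_0:P_0\to R\otimes\K$ be a homomorphism sending a minimal projection of the summand $e$ to a copy of $q_e$. For each $r$, choose a partial isometry from $\iota_0\alpha_1(1_r)$ to $\iota_0\alpha_0(1_r)$. The usual rotations in $2\times2$ matrices, carried out for all $r$ at once, give a path of equivariant homomorphisms from $\iota_0\alpha_1\oplus0$ to $\iota_0\alpha_0\oplus0$. Define $\iota_R(f,a)$ to be the loop which first runs through $\iota_0(f(t))\oplus0$ and then follows this path applied to $a$. Since $\iota_0$ and $\alpha_0$ are injective, so is $\iota_R$.

By the six-term sequence, $\mathrm K_1(B_R(T))$ is the abelian group generated by the $e$ with $T_e\supset T$, subject to $m_r^0=m_r^1$ for $T_r\supset T$. This is the Grothendieck group of the projections over $R(T)$, which is $\mathrm K_0(R(T))$. On the ideal $SP_0$, the map $\iota_R$ is homotopic to $S\iota_0$. This proves (3).
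\end{proof}

Fix a rank one projection $q_L\in C(\T^2)\otimes\mathrm M_2$ of Chern number one, and let $b=[q_L]-[1]$ be the Bott class.

\begin{lem}\label{bott}
Let $A\in\N$ be unital and be given any $k$ ideals. There are a separable C*-algebra $C$ over $X$ and an injective equivariant homomorphism $\iota:C\to A\otimes C(\T^2)\otimes\K$ with the following properties.
\begin{enumerate}
\item $C$ is the closure of an increasing union of subhomogeneous algebras of topological dimension at most two, on each of which $\iota$ is liftable.
\item $C$ and each $C(j)$ are generated as ideals by projections.
\item $[\id_A]\otimes b\in\iota_*\KK(X;A,C)$.
\end{enumerate}
\end{lem}
\begin{proof}
Apply Lemma \ref{model} to $A$ and to $R=C(\T)\otimes A$. Put
$$C_1=(C(\T)\otimes B_A)\oplus B_R,\qquad\iota_1=(\id\otimes\iota_A)\oplus\iota_R.$$
This pair has properties (1) and (2), by Lemma \ref{lift}.

Let $\rho_1,\dots,\rho_4$ be the endomorphisms of $A\otimes C(\T^2)\otimes\K$ obtained by setting a subset of the two circle coordinates equal to $1$. Give them the sign $\epsilon_i=\pm1$ according to the parity of the subset. Then $\wp=\sum_i\epsilon_i[\rho_i]$ is the projection onto the summand $S^2A$, and $[\id_A]\otimes b$ is an equivalence from $A$ onto that summand.

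By Lemma \ref{model}(3), the class $\wp\circ[\iota_1]$ induces a split surjection onto $\XK(S^2A)$. Indeed, $SB_A$ accounts for the even part and $B_R$ for the odd part. By Theorem \ref{UCT}, there is $\kappa\in\KK(X;A,C_1)$ such that $\wp\circ[\iota_1]\circ\kappa$ and $[\id_A]\otimes b$ agree on $\XK(A)$. They then differ by an invertible element of $\KK(X;A,A)$. After changing $\kappa$ by that element, they are equal.

Now let $C$ be the direct sum of four copies of $C_1$, and let $\iota$ be $\iota_1\oplus\rho_i\iota_1$ on the $i$th copy. Properties (1) and (2) persist. Since $\sum_i\epsilon_i=0$, the class $(\epsilon_i\kappa)_i$ is sent by $\iota_*$ to $[\id_A]\otimes b$.
\end{proof}

\begin{definition}
For $k\ge2$, put $q_k=q_L\oplus1_{k-1}$ and $Y_k=q_k(C(\T^2)\otimes\K)q_k$. For $m\ge2$, put
$$\Y_{k,m}=\{f\in C([0,1],Y_k\otimes\mathrm M_m):f(0)\in Y_k\otimes1,\ f(1)\in1\otimes\mathrm M_m\}.$$
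\end{definition}

This resembles a prime dimension drop algebra of \cite{JS}, except that $k$ and $m$ are \emph{not} required to be coprime.

\begin{prop}\label{Zmodel}
For all $k,m\ge2$, the algebra $\Z$ is the closure of an increasing sequence of unital subhomogeneous subalgebras, the first of which is isomorphic to $\Y_{k,m}$.
\end{prop}
\begin{proof}
(a) \emph{K-theory.} The group $\mathrm K_0(Y_k)$ is freely generated by $[1]=[q_k]$ and the class of a trivial line bundle. The six-term sequence for the ideal $S(Y_k\otimes\mathrm M_m)$ of $\Y_{k,m}$ therefore gives
$$\mathrm K_0(\Y_{k,m})=\mathbb Z[1]\oplus\frac{\mathrm K_1(Y_k)}{m\mathrm K_1(Y_k)},\qquad\mathrm K_1(\Y_{k,m})=\frac{\mathrm K_0(Y_k)}{m\mathrm K_0(Y_k)+\mathbb Z[1]}.$$
Take the following $3m$ self-maps of $\T^2$: the identity, $(z_1,z_2)\mapsto(\bar z_1,1)$, $(z_1,z_2)\mapsto(1,\bar z_2)$, and $3m-3$ constant maps. The sum of the pullbacks of $q_k$ has rank $3mk$ and Chern number one. So these maps define a unital embedding $Y_k\to Y_{3mk}$. It is zero on $\mathrm K_1$, and it multiplies the trivial line bundle by $3m$. The induced embedding $\omega:\Y_{k,m}\to\Y_{3mk,m}$ thus annihilates $\mathrm K_1$ and the torsion in $\mathrm K_0$.

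(b) \emph{A homotopy.} Write $\Y=\Y_{k,m}$. We claim that $f\mapsto f\otimes1$, as a map $\Y\to\Y\otimes\mathrm M_m$, is homotopic to the evaluation $f\mapsto f(1)\in1\otimes\mathrm M_m$. First conjugate by a path of unitaries in $\mathrm M_m\otimes\mathrm M_m$ from $1$ to the flip. This respects both boundary conditions, and it moves $f(t)$ into $Y_k\otimes1\otimes\mathrm M_m$. Then replace $f(t)$ by $f(\max(s,t))$, and let $s$ run from $0$ to $1$.

Tensor with $1_k$ and put $N=km$. Continue the homotopy through evaluations $\Y\to1\otimes\mathrm M_N$, along a path which passes through every point of $\T^2\times[0,1]$. We obtain unital homomorphisms $h_s:\Y\to\Y\otimes\mathrm M_N$, $s\in[0,1]$, with $h_0(f)=f\otimes1$. For any prescribed $s_0\in(0,1)$, we may parametrize them so that the $h_s$ with $s>s_0$ take values in $1\otimes\mathrm M_N$ and separate the elements of $\Y$.

(c) \emph{The connecting map.} There is an order zero map $\phi:\mathrm M_N\to\Z$ of norm one with $\tau(\phi(1))>1/2$, where $\tau$ is the trace of $\Z$ (see \cite{RW}). By projectivity, we may take its range to be in a term of the Jiang--Su inductive sequence. As $\Z$ has no non-trivial projections, $\phi(1)$ has spectrum $[0,1]$. So $\phi$ defines a unital embedding into $\Z$ of
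$$\mathcal C_N=\{f\in C([0,1],\mathrm M_N):f(0)\in\C1\}.$$
Choose $s_0>0$ so that $(s_0,1]$ has spectral measure at least $1/2$ for $\phi(1)$. The homotopy of (b) is a homomorphism $\Y\to\Y\otimes\mathcal C_N$. Composing with $\omega$ and this embedding gives
$$\Phi:\Y_{k,m}\to\Y_{3mk,m}\otimes\Z.$$

Since $\mathcal C_N$ is homotopy equivalent to $\C$, the map $\Phi$ agrees with $\omega$ on K-theory. For $f\ne0$, the ideal generated by $\Phi(f)$ contains a non-zero element of $1\otimes\Z$, and so is the whole algebra. For a tracial state $\mu$ on $\Y_{3mk,m}$, the part of $(\mu\otimes\tau)\circ\Phi$ coming from $s>s_0$ is independent of $\mu$. Hence the map induced by $\Phi$ on tracial states reduces norm distances by at least one half.

(d) \emph{The limit.} Put $k_n=(3m)^nk$, and let $\mathcal U$ be the limit of the algebras $\Y_{k_n,m}\otimes\Z^{\otimes n}$ under the maps $\Phi\otimes\id$. It is unital, nuclear and $\Z$-stable, and it satisfies the UCT. By (a) and (c), it is simple and has a unique tracial state, with $\mathrm K_0(\mathcal U)=\mathbb Z[1]$ and $\mathrm K_1(\mathcal U)=0$. Separable simple unital nuclear $\Z$-stable UCT algebras are classified by K-theory and traces (see \cite{CGSTW}), so $\mathcal U\cong\Z$. At the $n$th stage, replace each factor $\Z$ by a sufficiently late term of the Jiang--Su sequence. This gives the required increasing sequence.
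\end{proof}

\section{Approximation results and the structure theorem}

We first approximate $A$ at the twisted end of $\Y_{k,m}$, and then extend across the interval.

\begin{prop}\label{end}
Let $A\in\N$ be unital, let $F\subset A$ be a test set, and let $\eps>0$. There are $k\ge2$ and a liftable subhomogeneous subalgebra $C_0\subset A\otimes Y_k$, of topological dimension at most two, with $F\otimes1\subset_\eps C_0$.
\end{prop}
\begin{proof}
Take $D\subset A\otimes\mathrm M_m$, $\lambda$, $\theta$ and $X$ as in Remark \ref{data}. Put $R=A\otimes C(\T^2)\otimes\K$, and regard matrices over $A$ as constant functions in $R$. Define $\phi_0(a)=a\otimes q_L$ and $\phi_1(a)=a$. Then $[\phi_0]-[\phi_1]=[\id_A]\otimes b$. By Lemma \ref{bott} and Proposition \ref{factor}, there is $N$ such that
\begin{equation}\label{swap}
\phi_0\oplus\lambda^{\oplus N}\sim\phi_1\oplus\psi\quad\text{on }F,
\end{equation}
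where $\psi$ takes values in a liftable subhomogeneous subalgebra of $R$ of topological dimension at most two.

By Theorem \ref{AT}, applied to $\mathrm M_m(A)$, there is $l\ge2$ such that $\theta^{\oplus l}(F)$ lies approximately in a circle subalgebra. Put $k=mNl$. The map $a\mapsto a\otimes q_k$ is $\phi_0\oplus\phi_1^{\oplus(k-1)}$. Using $\phi_1^{\oplus m}\sim\theta\oplus\lambda$ and \eqref{swap}, we get
\begin{align*}
\phi_0\oplus\phi_1^{\oplus(k-1)}&\sim\phi_0\oplus\lambda^{\oplus N}\oplus\theta^{\oplus N}\oplus\phi_1^{\oplus(k-1-mN)}\\
&\sim\psi\oplus\theta^{\oplus N}\oplus\phi_1^{\oplus(k-mN)}\\
&\sim\psi\oplus\theta^{\oplus Nl}\oplus\lambda^{\oplus N(l-1)}.
\end{align*}
Each of the last three summands lies approximately in a liftable subhomogeneous subalgebra of topological dimension at most two. Take the block diagonal sum of these subalgebras, conjugate it by the unitary implementing the equivalence, and cut down by $1\otimes q_k$. The result is liftable by Lemma \ref{lift}.
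\end{proof}

\begin{prop}\label{local}
Let $A\in\N$ be unital, let $F\subset A$ be a test set, and let $\eps>0$. There are $k,m\ge2$ and a liftable subhomogeneous subalgebra $C\subset A\otimes\Y_{k,m}$, of topological dimension at most four, with $F\otimes1\subset_\eps C$.
\end{prop}
\begin{proof}
Take $C_0\subset A\otimes Y_k$ from Proposition \ref{end}, with a lift $\nu:C_0\to\F_n\otimes Y_k$. For $a\in F$, choose $c_a\in C_0$ with $c_a\approx a\otimes1$.

Let $\delta$ be small and $i_0$ large, as specified below. By Theorem \ref{AT}, there is a unital circle subalgebra $E\subset A\otimes\mathrm M_m$, $m\ge2$, which approximately contains $F\otimes1$, and which contains contractions $y_i$ with $\|y_i-a_i\otimes1\|<\delta$ for $i\le i_0$. Put $y_i=0$ for $i>i_0$. For large $l\ge2n$, the inclusion of $E$ lifts to a unital embedding $\mu:E\to\F_l\otimes\mathrm M_m$ with $\|\mu(y_i)-x_i\otimes1\|<\delta$ for $i\le i_0$.

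By Remark \ref{soft}, we can choose $\delta$ and $i_0$, depending only on $n$, $\eps$ and the elements $\nu(c_a)$, so that
$$h_s(x_i)=(1-s)\,x_i\otimes1+s\,\mu(y_i),\qquad s\in[0,1],$$
defines a homotopy of unital homomorphisms $h_s:\F_n\to\F_l\otimes\mathrm M_m$, and so that $(h_s\otimes\id)\nu(c_a)$ varies by less than $\eps$. We have $h_1=\mu\circ j$ for a homomorphism $j:\F_n\to E$. Put
\begin{multline*}
C=\{(c,f)\in C_0\oplus C([\tfrac12,1],E\otimes Y_k):\\ f(\tfrac12)=(j\otimes\id)\nu(c),\ f(1)\in E\otimes1\}.
\end{multline*}
This algebra is subhomogeneous. Its irreducible representations come from $C_0$, from $E$, and from $C_0(\frac12,1)\otimes E\otimes Y_k$, so its topological dimension is at most four.

Send $(c,f)$ to the function which equals $(h_{2t}\otimes\id)\nu(c)$ for $t\le\frac12$ and $(\mu\otimes\id)f(t)$ for $t\ge\frac12$. Its value at $0$ lies in $\F_l\otimes Y_k\otimes1$, and its value at $1$ lies in $\F_l\otimes1\otimes\mathrm M_m$. So we have a homomorphism $C\to\F_l\otimes\Y_{k,m}$. The induced map to $A\otimes\Y_{k,m}$ is injective, since it retains both $c$ and $f$. Thus $C$ is a liftable subalgebra.

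Finally, let $a\in F$, and choose $y_a\in E$ with $y_a\approx a\otimes1$. Let $f$ be the straight line from $(j\otimes\id)\nu(c_a)$ to $y_a\otimes1$. Then $(c_a,f)\approx a\otimes1$.
\end{proof}

We can now prove the results of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
The algebra $A$ has an approximate unit of projections. Applying Theorem \ref{AT} to matrix algebras over corners of $A$, we see that $A\otimes\Q$ is locally approximated by circle subalgebras. Hence it is an AT algebra (\cite{Ell1}).

Let $\Z_1,\Z_2,\dots$ be copies of $\Z$, and put $A_\infty=A\otimes\bigotimes_n\Z_n\cong A\otimes\Z$. Choose a dense sequence $(b_i)$ in $A_\infty$ with $b_i$ in the algebraic tensor product of $A,\Z_1,\dots,\Z_{i-1}$. We construct subhomogeneous subalgebras $S_n\subset A_\infty$, a dense sequence in each $S_n$, finite sets $G_n\subset S_n$, and homomorphisms $j_n:S_n\to S_{n+1}$ such that:
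\begin{enumerate}
\item[(i)] $\|j_n(s)-s\|<2^{-n}$ for $s\in G_n$, and $j_n(G_n)\subset G_{n+1}$;
\item[(ii)] $G_n$ contains the images, under the connecting maps, of the first $n$ terms of the dense sequences in $S_1,\dots,S_n$;
\item[(iii)] $\{b_1,\dots,b_n\}\subset_{1/n}G_n$.
\end{enumerate}
Each $S_n$ will have the form $C_n\otimes W_n$. Here $C_n$ is a liftable subhomogeneous subalgebra of $e_nAe_n\otimes\Y_n$, for some projection $e_n\in A$. The algebra $\Y_n$ is the first term of an increasing sequence in $\Z_n$ given by Proposition \ref{Zmodel}. The algebra $W_n$ is a tensor product of terms of the sequences already chosen in $\Z_1,\dots,\Z_{n-1}$.

Proposition \ref{local} gives $S_1$, with $W_1=\C$. Suppose that $S_n$ and $G_n$ are given, and fix a lift $\nu:C_n\to\F_l\otimes\Y_n$, where $\F_l$ belongs to the shape system of $e_nAe_n$. Choose $W_{n+1}\supset W_n\otimes\Y_n$ so large that it contains close approximations to the tensor factors of $b_1,\dots,b_{n+1}$ in $\Z_1\otimes\cdots\otimes\Z_n$.

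Next apply Propositions \ref{local} and \ref{Zmodel} to a large corner of $A$. This gives $\Y_{n+1}\subset\Z_{n+1}$ and $C_{n+1}$. We require $C_{n+1}$ to contain close approximations to $e_n$, to sufficiently many of the generators $a_i$ of $e_nAe_n$, and to the tensor factors of $b_1,\dots,b_{n+1}$ in $A$. Choose a projection in $C_{n+1}$ close to $e_n\otimes1$, and contractions in its corner close to those $a_i\otimes1$. By Remark \ref{soft}, they define a homomorphism $\pi':\F_l\to C_{n+1}$ which is as close as we wish to $\pi\otimes1$ on a prescribed finite set. Let $j_n$ be the composite
$$C_n\otimes W_n\xrightarrow{\ \nu\otimes\id\ }\F_l\otimes\Y_n\otimes W_n\xrightarrow{\ \pi'\otimes\id\ }C_{n+1}\otimes W_{n+1}=S_{n+1}.$$
Since $(\pi\otimes\id)\nu$ is the inclusion of $C_n$, we can make $\|j_n(s)-s\|<2^{-n}$ on $G_n$. Now choose $G_{n+1}$ to satisfy (i)--(iii).

By (i) and (ii), the limit $\iota_n(s)=\lim_rj_r\cdots j_n(s)$ exists in $A_\infty$ for every $s\in S_n$. It defines a homomorphism with $\iota_{n+1}j_n=\iota_n$, which moves the elements of $G_n$ by at most $2^{1-n}$. The algebras $\iota_n(S_n)$ are subhomogeneous and increasing, and their union is dense by (iii). Hence $A_\infty$ is an ASH algebra.
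\end{proof}

\begin{proof}[Proof of Theorem \ref{char}]
Theorem \ref{main} shows that (1) implies (2). Since $A$ is $\Z$-stable, the map $a\mapsto a\otimes1$ is a pointwise limit of isomorphisms $A\to A\otimes\Z$ (\cite{TW}). So (1) implies (4), by Propositions \ref{local} and \ref{Zmodel} applied to corners of $A$. Each of (2) and (4) implies (3).

Assume (3). Then $A$ is nuclear. If $I$ is an ideal and $C$ is a subalgebra, an element of $I$ within $\eps$ of $C$ is within $2\eps$ of $C\cap I$. So $I$ is locally approximated by subhomogeneous subalgebras. A separable nuclear algebra which is locally approximated by UCT subalgebras satisfies the UCT (\cite{Dad}). This proves (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{perm}]
Real rank zero, stable rank one, and condition (3) of Theorem \ref{char} pass to inductive limits. So does $\Z$-stability (\cite{TW}). This proves the first assertion.

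Let $0\to I\to E\to B\to0$ be an extension with $I$ and $B$ in the class and with zero boundary maps. Then $E$ is nuclear, it has real rank zero and stable rank one (\cite{LR}), and it is $\Z$-stable (\cite{TW}). Each ideal of $E$ is an extension of an ideal of $B$ by an ideal of $I$, and so satisfies the UCT. Apply Theorem \ref{char}.
\end{proof}

\end{document}
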